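# Complete Localization of Finite-Propagation Hamiltonians on Finitely Ramified Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a doubling graph of bounded treewidth, an arbitrarily weak i.i.d. potential whose law has infinite support localizes every bounded Hamiltonian of finite propagation, at all energies. For real Hamiltonians with finitely many distinct entries, the spectrum is shown to be pure point for every non-degenerate law.

## 1 Introduction

This paper shows that on a finitely ramified space disorder produces localization whatever the underlying Hamiltonian is. We call a graph finitely ramified if it is doubling and each ball can be separated from the complement of the doubled ball by a bounded number of edges. Every doubling graph of bounded treewidth has this property. Examples are the infinite Sierpinski gaskets of any dimension, the Vicsek trees and the strips.

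Let $H_0$ be a bounded self-adjoint operator of finite propagation on such a graph, and let $V$ be an i.i.d. potential with law $\mu$. If the support of $\mu$ is infinite, we prove that $H_0+V$ has almost surely pure point spectrum, with exponential and dynamical localization in every bounded energy interval. The law needs no density and no moments. The operator $H_0$ may be aperiodic or magnetic, and its hopping terms may vanish. If $H_0$ is real and has finitely many distinct entries, the spectrum is pure point for every $\mu$ other than a point mass, and the decay statements hold outside a finite set of energies. The precise statement is Theorem 6.3. The closing remarks show that none of the three hypotheses (doubling, small cuts, infinite support) can simply be dropped.

The question comes from the work of Aiello, Guido and Isola [1]. They attach to the infinite gasket a solenoid algebra of limit-periodic functions, a Roe-type algebra of geometric operators, and a trace per unit volume. In noncommutative geometry such data are the setting for the theory of transport in aperiodic media [2], where the basic question is which Hamiltonians can conduct. Our theorem answers this for all Hamiltonians of finite propagation at once, in the presence of disorder. It covers, for instance, the Laplacian with any magnetic field plus any real potential from the solenoid algebra.

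Complete localization in low dimension was predicted for fractals by Rammal and Toulouse [19]. For the Laplacian on the line and on strips it is classical, even for singular laws [4, 13]. See [15] for general stationary strips and [9] for non-stationary potentials on the line. These proofs use products of invertible transfer matrices, which are not available here. For the uniform law on $\mathbb Z^2$, pure point spectrum is proved in the recent preprint [18]. For discrete laws in higher dimension see [11] at large disorder and [14] near the spectral edge.

On the gasket, Teplyaev [24] determined the spectrum of the free Laplacian, which has many finitely supported eigenfunctions. Molchanov and Zheng [17] proved localization results and theorems of Simon–Spencer type [23] on non-percolating graphs, including the Sierpinski lattice. Molchanov [16] announced pure point spectrum at weak disorder for a wide class of potentials on similar graphs. Shou, Wang and Zhang [21, 22] proved Lifshitz tails and localization near the bottom of the spectrum, and they record the expectation that localization is complete. These works concern perturbations of the Laplacian.

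We borrow from [17, 23] the idea of placing rare barriers on small cuts. Those barriers cannot be made of high potential values here, nor of spectral gaps, since $H_0$ is arbitrary. We construct them by closing one transmission channel at a time. This uses Ramsey's theorem, the maximal determinant principle [8], and a Zariski density argument in the spirit of [7].

A second difficulty is that finitely supported eigenfunctions rule out both unique continuation and a Wegner estimate. We show instead that a fixed, small probability of resonance can be amplified. This step was suggested by Gouëzel's pivotal times [10].

Finally, we pass from one energy to all energies, a step which usually needs regularity of $\mu$ (cf. [5]). We use as test energies the complex resonances of the region in which an eigenfunction is best confined. The resulting estimate has the form introduced in [6].

Section 2 collects the preliminaries. Sections 3 and 4 construct the barriers and the random gates which protect them. Section 5 derives a maximum principle that holds with high probability, and Section 6 contains the main theorem.

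## 2 Preliminaries

### 2.1 Finitely ramified graphs

Let $X$ be an infinite connected graph with graph distance $d$ and closed balls $B(x,r)$. For $D\subset X$, let $\partial D$ be the set of **all** endpoints, inner and outer, of the edges leaving $D$. Put $\overline D=D\cup\partial D$ and $D^\circ=D\setminus\partial D$. We write $\|\psi\|_D$ for the $\ell^2$ norm on $D$. The boundary of a union, intersection or difference lies in the union of the boundaries. The letters $c,C$ denote positive constants independent of positions and scales.

**Definition 2.1.** $X$ is *finitely ramified* if there is $W\ge2$ such that:

- (a) for every $r>0$, each ball of radius $2r$ is covered by $W$ balls of radius $r$;
- (b) for all $x$ and $r\ge1$ there is a set $D(x,r)$ with $B(x,r)\subset D(x,r)\subset B(x,2r)$ and $|\partial D(x,r)|\le W$.

By (a), $|B(x,1)|\le W$ and balls grow polynomially. A finite set $D$ is determined by $\partial D\cap D$ and $\partial D\setminus D$. Hence, for fixed $w$, a ball of radius $r$ has only polynomially many subsets with $|\partial D|\le w$.

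On a gasket, one may take for $D(x,r)$ the union of the cells of a suitable size which meet $B(x,r)$. More generally we have the following.

**Proposition 2.2.** *If $X$ satisfies (a) and has finite treewidth, then it is finitely ramified.*

*Proof.* Let $k-2$ be the treewidth. For $r<10k$ take the ball itself. Otherwise choose $k$ spheres around $x$, with radii in $[r,2r]$ spaced by at least $r/2k$. Cover $B(x,2r)$ by $C_k$ balls of radius $r/10k$.

Suppose that $kC_k^k$ disjoint paths join $B(x,r)$ to the complement of $B(x,2r)$. Then $k$ of them, $P_1,\dots,P_k$, meet the $j$-th sphere in a common small ball $B_j$, for each $j$. The balls $B_j$ are disjoint. The sets $P_i\cup B_j$ are connected and pairwise intersecting, and no $k-1$ vertices meet all of them. This forces treewidth at least $k-1$ [20], a contradiction.

By Menger's theorem, a set of fewer than $kC_k^k$ vertices therefore meets all such paths. Let $D(x,r)$ consist of $B(x,r)$ and the vertices reachable from it by paths avoiding that set. ∎

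For a finite set $D$ and $r\ge1$ put
$$D[r]=D\cup\bigcup_{s\in\partial D}D(s,r).$$
This set lies between the $r$-neighbourhood and the $3r$-neighbourhood of $D$. Its boundary lies in $\bigcup_s\partial D(s,r)$, so $|\partial D[r]|\le W|\partial D|$.

**Lemma 2.3.** *Fix $\rho\ge1$. For all $x$ and all large $r$ there are $n\ge c\log^2r$ sets $D_i$ with $|\partial D_i|\le W^3$ such that each term of the sequence $B(x,r),D_1,\dots,D_n,B(x,8r)$ contains the $\rho$-neighbourhood of the preceding one.*

*Proof.* Take the sets $D(x,r)[10^a][10^b]$, for integers $\log_{10}\rho\le b<a\le\log_{10}r$, in lexicographic order. ∎

### 2.2 Random operators of finite propagation

From now on $X$ is finitely ramified, and $H_0$ is a bounded self-adjoint operator on $\ell^2(X)$ whose entries vanish beyond a fixed distance. Joining all pairs of vertices within that distance preserves Definition 2.1, with a larger $W$. So we assume that $H_0(x,y)=0$ for $d(x,y)>1$.

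Let $V(x)$, $x\in X$, be independent real random variables with law $\mu$. Then $H=H_0+V$ is self-adjoint on the domain of $V$. We write $H_\Lambda$ for its restriction to $\Lambda$. We assume one of the following:

- **(A)** $\operatorname{supp}\mu$ is infinite;
- **(B)** $\operatorname{supp}\mu$ is finite with at least two points, and $H_0$ is real with finitely many distinct entries.

Fix two distinct points $v_0,v_1\in\operatorname{supp}\mu$.

Choose $\beta$ so large that the weights $w_o(x)=(1+d(o,x))^{-\beta}$ have uniformly bounded $\ell^2$ norms. For almost every $\lambda$ with respect to the spectral measure of $\delta_o$, there is a function $\psi$ with
$$H\psi=\lambda\psi,\qquad \psi(o)\ne0,\qquad w_o\psi\in\ell^2(X).\tag{2.1}$$
This is the usual eigenfunction expansion. If $\mathsf E$ is the spectral resolution of $H$, one takes for $\psi(x)$ the density of $\langle\delta_x,\mathsf E(\cdot)\delta_o\rangle$ with respect to $\sum_yw_o(y)^2\langle\delta_y,\mathsf E(\cdot)\delta_y\rangle$.

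### 2.3 Green matrices and determinants

Let $L$ be an invertible matrix on a finite set $\Lambda$ which agrees with $H_0$ off the diagonal, and let $G=L^{-1}$. Then
$$[1_D,G]=G\,[H_0,1_D]\,G,\tag{2.2}$$
and $[H_0,1_D]$ is supported on $\partial D\times\partial D$. If $\operatorname{Im}L=-\Gamma\le0$, then
$$\operatorname{Im}G=G\Gamma G^*\ge0.\tag{2.3}$$

**Lemma 2.4.**

*(i) Let $L$ be invertible with $\operatorname{Im}L\le0$, and let $t_x$, $x\in F$, be real numbers of modulus $v>0$. Suppose that adding $t_x$ to the diagonal at one or two sites of $F$ multiplies $|\det L|$ by at most $K$. Then $|G(x,y)|\le C(K,v)$ for all $x,y\in F$.*

*(ii) Let $E\in\mathbb R$ and $F\subset\Lambda$, and fix $V$ on $\Lambda\setminus F$. Suppose that no nonzero vector vanishing on $F$ lies in $\ker(H_\Lambda-E)$. Then there is $V|_F\in\{v_0,v_1\}^F$ for which $H_\Lambda-E$ is invertible and the entries of its inverse on $F\times F$ are bounded in terms of $|v_1-v_0|$ only.*

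*Proof.* (i) The ratios of determinants are $1+t_xG(x,x)$ and
$$(1+t_xG(x,x))(1+t_yG(y,y))-t_xt_yG(x,y)G(y,x).$$
So $G(x,x)$ and $G(x,y)G(y,x)$ are bounded. By (2.3), $|G(x,y)-\overline{G(y,x)}|^2\le4|G(x,x)G(y,y)|$. The claim follows.

(ii) The determinant is affine in each $V(x)$. It is nonzero at $V|_F\equiv-i$, because a kernel vector would have to vanish on $F$. Hence it does not vanish identically on $\{v_0,v_1\}^F$. Maximize its modulus on this cube and apply (i). ∎

## 3 A barrier at every energy

Fix $E\in\mathbb R$ and put $C_E=\|H_0\|+|E|+|v_0|+|v_1|+1$.

A *chain* of width $w$ is a sequence of finite sets $D_0\subset\dots\subset D_n$ with $|\partial D_i|\le w$, each containing the $5$-neighbourhood of the preceding one. A *slab* of the chain is a set $\Omega=D_j\setminus D_i$ with $i<j$. Its boundary is $\partial D_i\cup\partial D_j$.

An *extension* of the slab at $z\in\mathbb C$ is an invertible matrix $L$, on a finite set containing $\overline\Omega$, which agrees with $H_0$ off the diagonal and with $H-z$ on the diagonal over $\Omega^\circ$. We put
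$$\mathcal B(L)=1_{\partial D_i}L^{-1}1_{\partial D_j}-1_{\partial D_j}L^{-1}1_{\partial D_i}.$$

**Definition 3.1.** The slab $\Omega$, with the potential $V|_{\Omega^\circ}$, is an *$(r,\varepsilon)$-barrier* at $z$ if it has an extension $L'$ such that $|L'(x,x)|\le C_E$ on $\partial\Omega$ and $\mathcal B(L')$ is at distance less than $\varepsilon$ from a matrix of rank at most $r$.

This is an open condition on $(H_0,V,z)$. Since $L'$ is invertible, a barrier at $E$ admits no nonzero solution of $H\psi=E\psi$ supported in $\Omega^\circ$.

**Lemma 3.2.** *Let $L,L'$ be extensions of $\Omega=D_j\setminus D_i$ at the same $z$, and let $G=L^{-1}$. There are matrices $T,T'$ supported on $\partial\Omega\times\partial\Omega$, of norm at most $\|H_0\|+\max_{\partial\Omega}|L(x,x)-L'(x,x)|$, such that*
$$[1_{D_i},G](x,y)=\big(G\,T'\,\mathcal B(L')\,T\,G\big)(x,y),\qquad x,y\notin\Omega.$$

*Proof.* Put $G'=L'^{-1}$, $T=L'1_\Omega-1_\Omega L$ and $T'=1_\Omega L'-L1_\Omega$. For $x,y\notin\Omega$ we have
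$$1_\Omega G\delta_y=G'TG\delta_y,\qquad \delta_x^*G1_\Omega=\delta_x^*GT'G'.$$
Let $D=\overline{D_i}$. Then $\partial D\subset\Omega$, and $1_D=1_{D_i}$ outside $\Omega$. Applying (2.2) to $G$ and then to $G'$ gives $[1_D,G](x,y)=(GT'[1_D,G']TG)(x,y)$. Finally, $[1_D,G']$ equals $\mathcal B(L')$ on $\partial\Omega$. ∎

**Proposition 3.3.** *For all $w$ and $\varepsilon>0$ there is $n$ with the following property. Every chain of width $w$ and length $n$ has a slab which becomes a $(0,\varepsilon)$-barrier at $E$ for some potential with values in $\operatorname{supp}\mu$.*

*The same $n$ works for all graphs, finite ones included, and all self-adjoint matrices of propagation one and norm at most $\|H_0\|$ (real ones, in case (B)).*

*Proof.* Let $\mathrm P(r)$ be the same statement for $(r,\varepsilon)$-barriers, for all $\varepsilon$. Lemma 2.4(ii) with $F=\Lambda$ gives $\mathrm P(2w)$. Assume that $\mathrm P(r)$ holds and $\mathrm P(r-1)$ fails. Then, for some $\varepsilon$, there are arbitrarily long chains in which no slab can be made an $(r-1,\varepsilon)$-barrier.

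*Step 1: a homogeneous limit.* In a very long chain of this kind select many sets, called junctions. Use $\mathrm P(r)$ to place an $(r,1/n)$-barrier strictly between any two consecutive junctions. Let $\Lambda$ be the closure of the last set of the chain, and let $F$ be the complement in $\Lambda$ of the interiors of the barriers. By the remark after Definition 3.1, Lemma 2.4(ii) applies. We obtain an invertible $L=H_\Lambda-E$ whose inverse $G$ has uniformly bounded entries on $F$.

Number the points of each junction boundary, and use Ramsey's theorem and compactness. Along a subsequence $n\to\infty$ we find $n$ junctions $D_i$, with boundaries $J_i$ of a common cardinality, such that, uniformly in $i<j$,
$$G(J_i,J_i)\to G_0,\quad G(J_i,J_j)\to G_+,\quad G(J_j,J_i)\to G_-=G_+^*,\quad [H_0,1_{D_i}]\to\Theta .$$
We may also assume that $V|_{J_i}=V_*$ and $1_{D_i}|_{J_i}=\Pi$ do not depend on $i$ or $n$.

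Put $\Delta=G_+-G_-$ and $N=G_0-G_+$, so that $N^*=N+\Delta$. Apply (2.2) with the cut at one junction and the two entries at other junctions. This gives
$$G_\pm\Theta G_\pm=\pm G_\pm,\qquad G_\pm\Theta G_\mp=0 .$$
Hence $\Delta\Theta G_\pm=G_\pm$, and therefore
$$\mathcal V:=\operatorname{ran}G_++\operatorname{ran}G_-=\operatorname{ran}\Delta,\qquad \Delta^*\Theta\Delta=-\Delta .\tag{3.1}$$

By Lemma 3.2, the matrix $\left(\begin{smallmatrix}0&G_+\\-G_-&0\end{smallmatrix}\right)$ is a limit of matrices of rank at most $r$. So $\dim\mathcal V\le r$. Also $\mathcal V\neq0$, since otherwise the slab between two junctions would eventually be a $(0,\varepsilon)$-barrier.

Let $\mathbf G$ be the limiting Hermitian block matrix on finitely many consecutive junctions. For $\psi=\mathbf Gf$ put
$$\chi_j=G_-\sum_{i<j}f_i+G_+\sum_{i\ge j}f_i\in\mathcal V .$$
Then
$$\psi_j=\chi_j+Nf_j=\chi_{j+1}+N^*f_j .\tag{3.2}$$
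If $f_j=-t_j\psi_j$ for a real diagonal matrix $t_j$, this reads
$$\chi_j=(1+Nt_j)\psi_j,\qquad\chi_{j+1}=(1+N^*t_j)\psi_j.\tag{3.3}$$

*Step 2: blocking sequences.* Call $t$ *admissible* if $V_*+t$ has entries in $\operatorname{supp}\mu$. We claim that for every $\theta>0$ there are admissible $t_1,\dots,t_k$ and a unit vector $e\in\mathcal V$ such that the solutions of (3.3), $1\le j\le k$, have two properties:

1. if $\chi_1=\chi_{k+1}=0$, then all $\psi_j$ vanish;
2. if $\chi_1\in\mathcal V$, then $|\langle e,\chi_1\rangle|\le\theta\|\chi_{k+1}\|$.

When $1+Nt$ is invertible, put
$$\Phi(t)=(1+N^*t)(1+Nt)^{-1}=1+\Delta t(1+Nt)^{-1}.$$
This matrix preserves $\mathcal V$, and its restriction to $\mathcal V$ has determinant of modulus one. If the products of admissible $\Phi(t)$ are unbounded on $\mathcal V$, the claim follows: take a product of norm at least $1/\theta$, and let $e$ be its top right singular vector.

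In case (B), $\Delta$ is real and antisymmetric. Choose $x$ with $\Delta\delta_x\neq0$, so that evaluation at $x$ is nonzero on $\mathcal V$. Let $t$ exchange $v_0$ and $v_1$ at $x$, and let $v$ be its nonzero entry. Then (3.3) gives
$$\chi_j(x)=(1+vN(x,x))\psi_j(x),\qquad\chi_{j+1}=\chi_j+v\psi_j(x)\Delta\delta_x .$$
If $1+vN(x,x)=0$, the claim holds with $k=1$ and with $e$ proportional to the projection of $\delta_x$ on $\mathcal V$. Otherwise, since $\Delta(x,x)=0$, the map $\Phi(t)|_{\mathcal V}$ is a nontrivial unipotent, and its powers are unbounded.

In case (A), suppose that the products are bounded. Their closure is then a compact group, so they preserve an inner product on $\mathcal V$. This is a rational identity in $t$, and the admissible $t$ are Zariski dense. It therefore holds for all real diagonal $t$ with $1+Nt$ invertible.

Take $t=s1$ with $s\to\infty$. Fix $\chi\in\mathcal V$ and put $\psi=(1+sN)^{-1}\chi$. Both $\psi+sN\psi$ and $\psi+sN^*\psi$ stay bounded. Moreover $\psi$ is orthogonal to $\ker N\cap\ker N^*$, because $\chi$ and $N\psi$ are. Hence $\psi\to0$.

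On the other hand, conservation of current gives $\langle\chi,\Theta\chi\rangle=\langle\psi,\Theta\psi\rangle$. To see this, use four junctions. Put $f_2=0$ and $f_3=-s\psi$, and choose $f_1,f_4$ so that $\chi_3=\chi$. By (3.2), $u=Gf$ tends to $\chi$ on $J_2$ and to $\psi$ on $J_3$. Since $Lu=f$, the quantity $\langle u,[H_0,1_{D_3}-1_{D_2}]u\rangle$ equals $\langle f_3,\Pi u_3\rangle-\langle \Pi u_3,f_3\rangle$, which tends to zero.

Letting $s\to\infty$, we get $\langle\chi,\Theta\chi\rangle=0$ for all $\chi\in\mathcal V$. By polarization this contradicts (3.1). The claim is proved.

*Step 3: the rank drops.* Label consecutive junctions $-1,0,\dots,k+1$, and put $J=J_{-1}\cup J_{k+1}$. Let $\mathbf t$ equal $-i$ on $J$, zero on $J_0$, and $t_j$ on $J_j$ for $1\le j\le k$.

Suppose that $\xi$ is supported on $J$, and that $\psi=\mathbf Gf$ with $f=\xi-\mathbf t\psi$. Since $\langle f,\psi\rangle$ is real, we have $\|\psi\|_J\le\|\xi\|$, and so $\|f\|_J\le2\|\xi\|$. By (3.2), both $\psi_0=\chi_1$ and $\chi_{k+1}$ have norm at most $c_1\|\xi\|$, where $c_1=1+2\|N\|$.

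For $\xi=0$, property 1 now shows that $1+\mathbf G\mathbf t$ is invertible. Put $\mathbf G'=(1+\mathbf G\mathbf t)^{-1}\mathbf G$. The block $\mathbf G'(J_0,J)$ has range in $\mathcal V$. By property 2, it is within $c_1\theta$ of a matrix of rank at most $r-1$. The same bound with $+i$ in place of $-i$ gives $\|\mathbf G'(J,J_0)\|\le c_1$.

For large $n$, the matrix $L+\mathbf t$ is thus an extension of $D_{k+1}\setminus D_{-1}$, for a potential with values in $\operatorname{supp}\mu$. By (2.2),
$$\mathcal B(L+\mathbf t)\to\mathbf G'(J,J_0)\,\Theta\,\mathbf G'(J_0,J).$$
If $c_1^2\|\Theta\|\theta<\varepsilon$, this slab is eventually an $(r-1,\varepsilon)$-barrier, a contradiction. ∎

## 4 A random gate against resonances

Lemma 3.2 shows that a barrier is effective when the Green matrix is bounded on its boundary. We now ensure this with probability close to one, whatever the potential is elsewhere.

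**Definition 4.1.** A *gate* consists of finite sets $D^-\subset D^*\subset D^+$, a finite set $\Sigma$ containing
$$S=(D^+\setminus D^-)\cup\partial D^-\cup\partial D^+,$$
and a probability law $\nu$ for $V|_\Sigma$. Under $\nu$, the potential is required to be deterministic on the *collar* $\Sigma\setminus S$.

Note that $\partial D^*\subset S$.

**Proposition 4.2.** *Let $\delta>0$. There are constants $\rho_0,\bar v,p_0>0$ and a finite set $\mathcal E\subset\mathbb R$, empty in case (A), such that every nonempty finite $D$ with $|\partial D|\le W^4$ has a gate with the following properties.*

*(i) We have $D\subset D^-$, $\Sigma\cap D=\emptyset$ and $|\partial D^*|\le W^5$. The set $D^+\cup\Sigma$ lies in the $\rho_0$-neighbourhood of $D$.*

*(ii) We have $p_0\nu\le\mu^{\otimes\Sigma}$, and $|V|\le\bar v-1$ holds $\nu$-almost surely. The eigenvalues of $H$ restricted to the collar lie in $\mathcal E$.*

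*(iii) For each real $E\notin\mathcal E$ there are a complex neighbourhood $\mathcal U$ and $\kappa>0$, both independent of $D$, with the following property. Let $z\in\mathcal U$ with $\operatorname{Im}z>0$. Let $L$ be a matrix on a finite set containing $\overline\Sigma$ which agrees with $H_0$ off the diagonal and with $H-z$ on $\Sigma$. Assume that its other diagonal entries are deterministic, with negative imaginary part. Then the polynomial $p(V|_S)=\det L$ satisfies*
$$\nu\Big(|p(V|_S)|<\kappa\sup_{[-\bar v,\bar v]^S}|p|\Big)\le\delta.\tag{4.1}$$

*Proof in case (A).* Take $D^-=D^*=D^+=D[10]$ and $\Sigma=S$. Choose $q\ge W^5/\delta$ disjoint compact intervals of positive $\mu$-measure, and choose $\bar v$ accordingly. Under $\nu$, each site independently picks one of the intervals uniformly, and then a value from $\mu$ conditioned on that interval.

The intervals are at positive distance from each other. So there is $\kappa_1>0$ such that any affine function $\ell$ satisfies $|\ell|\ge\kappa_1\sup_{[-\bar v,\bar v]}|\ell|$ on all of them but at most one. Start from a maximizer of $|p|$, and replace its coordinates by the random ones, one at a time. Each replacement loses more than the factor $\kappa_1$ with conditional probability at most $1/q$. This gives (4.1). ∎

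*Proof in case (B).* We first work at a very large energy, and then transfer the result by an algebraic argument.

*Step 1: rooted matrices.* Consider real symmetric matrices $A$ of propagation one, with entries among those of $H_0$, on finite or countable graphs $Y$ of degree at most $W$. Each graph has a set $N_0$ of at most $2W^5$ roots, and every vertex is at finite distance from $N_0$. We call this distance the *depth*, and write $N_m$ for the set of vertices of depth at most $m$. These rooted matrices form a compact space under local convergence.

Configurations $\sigma$ take values in $\{v_0,v_1\}$. Fix a real $E_1>2\sup\|A+\sigma\|$ which is transcendental over the field generated by $v_0,v_1$ and the entries of $H_0$.

Let $\mathcal I(\sigma)$ be the space of finitely supported $\psi$ with $(A+\sigma-E_1)\psi=0$ off $N_0$. Such a $\psi$ is determined by its values on $N_0$. Choose $\sigma^0$ maximizing $\dim\mathcal I$, and choose $j\ge1$ such that all elements of $\mathcal I(\sigma^0)$ are supported in $N_{j-1}$. From now on we use only configurations equal to $\sigma^0$ on $N_j$. By maximality, they all satisfy $\mathcal I(\sigma)=\mathcal I(\sigma^0)$.

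Let $T$ be the set of vertices of depth $j$, and $U$ the set of vertices of greater depth. Put
$$M_\sigma(z)=A_{TU}(A+\sigma-z)_U^{-1}A_{UT}.$$
Let $\mathcal C(z)\subset\mathbb C^T\oplus\mathbb C^T$ be the space of pairs
$$\big(\phi|_T,\ ((A+\sigma^0-z)\phi)|_T\big),$$
where $\phi$ is supported in $N_j$ and $(A+\sigma^0-z)\phi=0$ at depths $1,\dots,j-1$. The word Lagrangian refers to the bilinear form $a\cdot b'-a'\cdot b$ on $\mathbb C^T\oplus\mathbb C^T$. By the Neumann series, $M_\sigma(E_1)$ depends continuously on $\sigma$ and on the rooted matrix.

*Step 2: transversality is dense.* Let $\mathcal Z\subset\mathcal C(E_1)$ be Lagrangian. We claim that the set of $\sigma$ for which $\mathcal Z$ meets the graph of $M_\sigma(E_1)$ nontrivially has empty interior.

Suppose that it contains all configurations equal to some $\sigma$ on $N_m$, with $m\ge j$. Replace the values of $\sigma$ at depth $m+1$ by complex variables $t$. Consider the functions $\psi\in\ell^2(T\cup U)$ which solve the eigenvalue equation on $U$ and satisfy $(\psi|_T,-A_{TU}\psi)\in\mathcal Z$. Eliminating the depths beyond $m+1$ gives a square linear system. Its determinant is affine in each $t_x$ and vanishes when $t$ takes values in $\{v_0,v_1\}$. So it vanishes for all $t$.

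Near a point $t$ where the solution space has minimal dimension, there is a continuous family $\psi_t$ of nonzero solutions. Since $\mathcal Z$ is Lagrangian, Green's identity gives
$$\sum_x(t_x-t'_x)\psi_t(x)\psi_{t'}(x)=0 .$$
Letting $t'\to t$ along each coordinate, we get $\psi_t(x)^2=0$ at depth $m+1$. Hence $\psi_t$ is finitely supported and solves the equation for $\sigma$. It is not identically zero on $T$, because $(A+\sigma-E_1)_U$ is invertible. Its boundary data lie in $\mathcal C(E_1)$, so it extends to an element of $\mathcal I(\sigma)$ which is nonzero on $T$. This contradicts the choice of $j$.

*Step 3: a finite family.* Consider the Plücker vectors of the graphs of $M_\sigma(E_1)$. Choose a cylinder of configurations on which their span has minimal dimension $k$. In this cylinder, the preimage of any proper subspace of the span is closed and nowhere dense. So we can pick $\sigma_1,\dots,\sigma_q$ in it, with $q\ge k/\delta$, such that any $k$ of their Plücker vectors generate the span.

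Failure of transversality to $\mathcal Z$ is a linear condition on the Plücker vector. By Step 2, it is nontrivial on the span. Therefore the following holds at $z=E_1$:

> $(*)$ Every Lagrangian subspace of $\mathcal C(z)$ is transversal to the graph of $M_{\sigma_i}(z)$ for all but fewer than $k$ indices $i$.

The Lagrangian subspaces of $\mathcal C(E_1)$ form a compact set. Hence $(*)$ persists, with the same $j$, for all rooted matrices which agree with $A$ to a sufficiently large depth. There we continue the $\sigma_i$ by $v_0$ beyond that depth. By compactness, every rooted matrix has such data $(j,\sigma^0,\sigma_1,\dots,\sigma_q)$ with $j$ below a uniform bound $j_0$.

*Step 4: the gate.* Fix an integer $a$ with $10^a>j_0+5$. Put
$$D_-=D[10^a],\qquad D^*=D[10^{a+1}],\qquad D_+=D[10^{a+2}],\qquad\Sigma=D_+\setminus D_- .$$
Apply Step 3 to $H_0$ on $\overline\Sigma$, with roots $\overline\Sigma\setminus\Sigma$. Define
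$$D^-=\{x:d(x,D_-)\le j\},\qquad D^+=\{x:d(x,X\setminus D_+)>j\}.$$
Then $U\subset S\subset T\cup U$. Let $\nu$ be the law of $\sigma_i$ for a uniform index $i$. Only finitely many rooted matrices occur as $D$ varies, and we make one choice for each.

Outside a finite set of $z$, which does not contain the transcendental number $E_1$, the matrices $(A+\sigma_i-z)_U$ are invertible and $\mathcal C(z)$ is a regular map into a Grassmannian. There, the set where $(*)$ fails is Zariski closed, being the projection of a closed set along the projective variety of Lagrangian subspaces. It misses $E_1$, so it is finite. Let $\mathcal E$ consist of the real points of all these finite sets, together with the eigenvalues of the collars. Then (i) and (ii) hold.

For (iii), let $Z$ be the Schur complement on $T$ obtained by eliminating from $L$ all sites outside $T\cup U$. Let $c_0$ be the determinant of the eliminated block. The matrix $Z$ is symmetric, and its graph lies in $\mathcal C(z)$. Let $|Z|_*$ be the largest modulus of a minor of $Z$, the empty minor included. Then
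$$\sup|p|\le C|c_0|\,|Z|_*,\qquad |p(\sigma_i)|\ge c\,|c_0|\,|\det(Z-M_{\sigma_i}(z))| .$$
The ratio $|\det(Z-M)|/|Z|_*$ extends continuously to the Grassmannian, and it vanishes exactly where transversality fails. By $(*)$ and compactness, the $k$-th smallest of these $q$ ratios is bounded below for $z$ near $E$. This gives (4.1). ∎

## 5 A maximum principle in probability

Fix $\delta=8^{-5}/6$, and let $\mathcal E$ be the corresponding set from Proposition 4.2. Define
$$\mathcal A(x,r)=\{D:\ B(x,r)\subset D\subset B(x,8r),\ |\partial D|\le W^5\},\qquad \alpha_\psi(x,r)=\min_{D\in\mathcal A(x,r)}\|\psi\|_{\partial D}.$$
For $\operatorname{Im}z>0$ and real $\lambda$, put $h(z,\lambda)=|z-\lambda|^2/\operatorname{Im}z$. For real $z$, put $h(z,z)=0$; in that case (5.1) below is asserted only for $\lambda=z$.

**Proposition 5.1.** *Let $E\in\mathbb R\setminus\mathcal E$ and $0<\varepsilon<1$. There are $K,c,C>0$ and a complex neighbourhood $\mathcal U$ of $E$ with the following property. Let $z\in\mathcal U$ with $\operatorname{Im}z\ge0$, let $r\ge1$, and let $\Omega$ be a finite set containing $B(x,8r)\setminus B(x,r)$. With probability at least $1-Ce^{-c\log^2r}$, for all real $\lambda$ and all $\psi$ with $H\psi=\lambda\psi$ on $\Omega$,*
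$$\alpha_\psi(x,r)\le\varepsilon\|\psi\|_{\partial\Omega}+K\sqrt{h(z,\lambda)}\,\|\psi\|_\Omega .\tag{5.1}$$
*This event depends only on $V|_\Omega$.*

*Proof.* If (5.1) fails at a real $z$, it fails at $z+i\eta$ for all small $\eta>0$. By Fatou's lemma we may therefore assume $\operatorname{Im}z>0$. We may also assume that $r$ is large.

*Step 1: locks.* A *lock* will consist of two gates with a $(0,\varepsilon_1)$-barrier between them. The number $\varepsilon_1$ is chosen in Step 2, in terms of $\varepsilon$ and the constants of Proposition 4.2.

Let $|\partial D|\le W^3$, and fix $a$ with $10^a\ge\rho_0+5$. Take the gate on $D$, then the chain $D[10^{j}]$ for $a\le j\le a+n$, and then the gate on $D[10^{a+n+1}]$. Let $\Omega_b$ be the slab between the set $D^+$ of the first gate and the set $D^-$ of the second. Its boundary lies in the two sets $S$, and its interior is disjoint from them.

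By Proposition 3.3, for large $n$ the chain contains a barrier of any prescribed strength. Keep the potential of this barrier and that of the collars. Choose the remaining values on $\overline{\Omega_b}$ by Lemma 2.4(ii), which applies because $E$ is not an eigenvalue of a collar. Lemma 3.2 then shows that $\Omega_b$ is a $(0,\varepsilon_1)$-barrier at $E$.

The sets $\overline{\Omega_b}$ have bounded cardinality. So the restrictions of $H_0$ to them range in a compact set of matrices, to all of which the construction applies. In case (B) this set is finite. Being a barrier is an open condition. Hence finitely many potentials suffice, and they remain barriers for all $z$ in a fixed neighbourhood of $E$ and under all sufficiently small changes of their values.

Define the law of a lock as follows. The two gates are independent. Each site of $\Omega_b^\circ$ outside the collars independently has the law $\mu$ conditioned to lie close to its barrier value. There is $p>0$, independent of $D$, such that $p$ times this law is dominated by the product of the $\mu$'s.

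Build disjoint, nested locks on the $n_0\ge c\log^2r$ sets of Lemma 2.3, with $\rho$ large. Enlarging the probability space, we may declare each lock *active* with probability $p$, independently, in such a way that an active lock has the law just described. Condition on the set of active locks and on the potential outside them. Number the active locks $1,\dots,n$ from the inside out. Since $\mathbb E\,2^{-n}=(1-p/2)^{n_0}$, it suffices to bound the conditional probability of failure by $64\cdot2^{-n}$.

*Step 2: three locks shield the middle one.* For lock $i$, let $S_i$ be the union of its two sets $S$. Let $P_i^-$ be the set $D^-$ of its first gate, and $P_i^+$ the set $D^+$ of its second gate. Put $P_0^+=\emptyset$, $P^-_{n+1}=X$ and $S_0=S_{n+1}=\emptyset$. For $0\le l<m\le n+1$ let
$$\Omega_{lm}=\Omega\cap(P_m^-\setminus P_l^+),\qquad L_{lm}=H_{\Omega_{lm}}-z-i1_{\partial\Omega_{lm}},$$
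where the potential is replaced by zero on $S_l\cup S_m$. Then $G=L_{lm}^{-1}$ depends only on the locks strictly between $l$ and $m$.

Put $C_0=\|H_0\|+\bar v+1$. For $l<i<m$, say that $i$ is *shielded* in $(l,m)$ if
$$\|1_{S_i}G1_{\partial\Omega_{lm}}\|\le\frac{\varepsilon}{4C_0},\qquad\sqrt{\operatorname{Im}z}\;\|1_{S_i}G\|\le\frac K2 .$$

Let $l<i_1<i_2<i_3<m$, and condition on everything except the six gates of these three locks. We claim that $i_2$ is shielded with probability at least $1-8^{-5}$.

Let $S'=S_{i_1}\cup S_{i_2}\cup S_{i_3}$. Start from a maximizer of $|\det L_{lm}|$ over $[-\bar v,\bar v]^{S'}$, and substitute the six random gates one at a time. By (4.1), with probability at least $1-6\delta$ the determinant is at least $\kappa^6$ times its maximum. Lemma 2.4(i), with $v=1$, then gives $\|1_{S'}G1_{S'}\|\le K_0$. By (2.3),
$$\operatorname{Im}z\,\|1_{S'}G\|^2\le K_0,\qquad \|1_{S'}G1_{\partial\Omega_{lm}}\|^2\le K_0 .$$
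Take $K=2\sqrt{K_0}$. Every point of $\partial\Omega_{lm}$ is separated from $S_{i_2}$ by the barrier of $i_1$ or by that of $i_3$. Lemma 3.2 therefore gives
$$\|1_{S_{i_2}}G1_{\partial\Omega_{lm}}\|\le C K_0^{3/2}\varepsilon_1 .$$
Neither $C$ nor $K_0$ depends on $\varepsilon_1$. Choosing $\varepsilon_1$ small proves the claim.

*Step 3: amplification.* Suppose that $\psi$ violates (5.1), and put $b_i=\|\psi\|_{S_i}$. Thus $b_0=b_{n+1}=0$. For $1\le i\le n$ we have $b_i\ge\alpha_\psi(x,r)$, since $S_i$ contains the boundary of a set $D^*\in\mathcal A(x,r)$.

On $\Omega_{lm}$ we have $L_{lm}\psi=(\lambda-z)\psi+\xi$, where $\xi$ is supported on $\partial\Omega_{lm}$ and
$$\|\xi\|\le C_0(\|\psi\|_{\partial\Omega}+b_l+b_m).$$
If $i$ were shielded in $(l,m)$ and $b_l,b_m\le b_i$, we would get
$$b_i\le\frac\varepsilon4\big(\|\psi\|_{\partial\Omega}+2b_i\big)+\frac K2\sqrt{h(z,\lambda)}\,\|\psi\|_\Omega,$$
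which implies (5.1). So no such $i$ is shielded.

Build a binary tree on $\{1,\dots,n\}$ as follows. The root is an index minimizing $b_i$, and the two subtrees are built in the same way from the indices on its left and on its right. The subtree of any node is an interval $\{l+1,\dots,m-1\}$ on which $b_i\ge\max(b_l,b_m)$. Hence none of its indices is shielded in $(l,m)$.

There are at most $4^n$ such trees. Fix one and go through its nodes from the leaves to the root. Call an index *fresh* if it lies in no subtree marked so far. Mark the subtree of the current node if it contains at least three fresh indices; it then contains at most five. At least $(n-2)/5$ subtrees are marked.

For each marked subtree $(l,m)$ choose three indices which were fresh when it was marked. Consider the event that the middle one is not shielded in $(l,m)$. The events attached to previously marked subtrees do not depend on these three locks. By Step 2 and successive conditioning, all the events occur with probability at most $8^{-(n-2)}$. Summing over the trees gives $4^n8^{-(n-2)}=64\cdot2^{-n}$. ∎

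## 6 Pure point spectrum and exponential localization

Proposition 5.1 concerns a deterministic $z$. The next lemma supplies a short list of values of $z$ which serves all eigenfunctions.

**Lemma 6.1.** *Let $E\in\mathbb R$, $q\ge1$, and let $Y$ be finite and nonempty. There is a set $\mathcal T(Y)$ of at most $Cq|Y|^2$ points of the closed upper half-plane, depending only on $V|_Y$, with the following property. If $|\lambda-E|\le1$, $H\psi=\lambda\psi$ on $Y$ and $\|\psi\|_Y\ne0$, then some $z\in\mathcal T(Y)$ satisfies*
$$|z-\lambda|\le h(z,\lambda)\le q^{-1}\min\big\{1,\ \|\psi\|^2_{\partial Y}/\|\psi\|_Y^2\big\}.$$

*Proof.* Let $\bar\zeta_j$ be the eigenvalues of $M=H_Y-i1_{\partial Y}$, so that $\operatorname{Im}\zeta_j\ge0$. Put the real $\zeta_j$ in $\mathcal T(Y)$. This settles the case where $\lambda$ is one of them.

Otherwise let $G=(M-\lambda)^{-1}$. Then $\psi|_Y=G\xi$, where $\xi$ is supported on $\partial Y$ and $\|\xi\|\le C\|\psi\|_{\partial Y}$. By (2.3),
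$$\|G1_{\partial Y}\|^2\le\operatorname{tr}\operatorname{Im}G=\sum_j\frac{\operatorname{Im}\zeta_j}{|\zeta_j-\lambda|^2}.$$
So some non-real $\zeta_j$ satisfies $h(\zeta_j,\lambda)\le C|Y|\,\|\psi\|_{\partial Y}^2/\|\psi\|_Y^2$. Also $h(E+i,\lambda)\le2$.

It remains to improve these bounds by a factor $Cq|Y|$. Let $\zeta$ be one of the non-real $\zeta_j$, or $E+i$. Map the half-plane onto the unit disc so that $\zeta\mapsto0$, $z\mapsto u$ and $\lambda\mapsto e^{i\vartheta}$. Then
$$\frac{h(z,\lambda)}{h(\zeta,\lambda)}=\frac{|u-e^{i\vartheta}|^2}{1-|u|^2}.$$
Take $\lceil2\pi/s\rceil$ equally spaced points on the circle $|u|=1-s$. For every $\lambda$, one of them makes this ratio at most $4s$. Add these points to $\mathcal T(Y)$ for each $\zeta$, with $s=c/(q|Y|)$. ∎

For $o,y\in X$ with $d(o,y)=R$, let $\mathcal Y$ be the family of nonempty sets $Y\subset B(o,2R)$ with $\operatorname{diam}Y\le R/3$ and $|\partial Y|\le W^6$. We say that $\psi$ *splits* if some $Y\in\mathcal Y$ has $\|\psi\|_Y\neq0$ and $\|\psi\|_{\partial Y}=0$. If such a $\psi$ solves $H\psi=\lambda\psi$, then $1_Y\psi$ is a finitely supported eigenfunction.

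**Proposition 6.2.** *Every $E\in\mathbb R\setminus\mathcal E$ has a real neighbourhood $I$, and constants $C,c,\gamma>0$, such that the following holds for all $o,y$ with $d(o,y)=R$ large. With probability at least $1-Ce^{-c\log^2R}$, every solution of $H\psi=\lambda\psi$ with $\lambda\in I$ and $w_o\psi\in\ell^2$ either splits or satisfies*
$$\min\{|\psi(o)|,|\psi(y)|\}\le Ce^{-\gamma R}\|w_o\psi\| .$$

*Proof.* Apply Proposition 5.1 with $\varepsilon=\min\{8^{-\beta}/2,\ 1/(4\sqrt W)\}$. Choose $q\ge K^2/\varepsilon^2$ so large, and $I\subset[E-1,E+1]$ so small, that $\mathcal U$ contains all points within $1/q$ of $I$. Put $r_j=2R\,8^j$ and $k_1=\lfloor\frac12\log_2R\rfloor$.

*Step 1: the good event.* Fix $Y\in\mathcal Y$, and fix $z\in\mathcal U$ with $\operatorname{Im}z\ge0$. Let $x_0\in\{o,y\}$ be a point at distance at least $R/3$ from $Y$.

Call $(x,r)$ *good* if (5.1) holds for all $\Omega$ with $B(x,8r)\subset\Omega\subset B(x,33r)$ and $|\partial\Omega|\le W^6$. Let $X_k$ be a maximal $2^k$-separated subset of $X$. For $k_0\le k\le k_1$, call $u\in X_k\cap B(x_0,R/5)$ *$k$-bad* if $(x,2^k)$ is not good for some $x\in B(u,2^k)$. This event depends only on the potential in $B(u,34\cdot2^k)$. It involves polynomially many pairs $(x,\Omega)$, so its probability is at most $e^{-ck^2}$ when $k_0$ is large.

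We require the following:

- (a) (5.1) holds for $(o,r_j)$ and $\Omega=D\setminus Y$, for all $j\ge0$ and $D\in\mathcal A(o,r_{j+1})$.
- (b) (5.1) holds for $(x,2^{k_1+1})$ and $\Omega=D\setminus Y$, for all $x\in B(x_0,R/5)$ and $D\in\mathcal A(o,r_0)$.
- (c) There is no $k$-bad point with $k\ge k_1-1$.
- (d) For each $k$, every walk of length $n>R/8$ starting at $x_0$ visits at most $C_1n/(k^22^k)$ distinct $k$-bad points.

By a union bound, (a), (b) and (c) fail with probability at most $Ce^{-c\log^2R}$.

For (d), put $m=\lceil n/2^k\rceil$. Sample the walk every $2^k$ steps and project to $X_k$. By doubling, the points of $X_k$ which it visits lie in one of $C^m$ sets, each of cardinality at most $Cm$. Any $j$ points of $X_k$ include $j/C$ points for which the events of being $k$-bad are independent. So (d) fails for given $k$ and $n$ with probability at most
$$C^m\,2^{Cm}\,e^{-cC_1m}\le e^{-m},$$
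if $C_1$ is large, independently of $k_0$. The sum over $k$ and $n$ is at most $Ce^{-c\sqrt R}$. We now fix $k_0$ so that also $240\,C_1\sum_{k\ge k_0}k^{-2}\le1/2$.

Conditions (a)–(d) depend only on the potential outside $Y$, whereas $\mathcal T(Y)$ depends only on $V|_Y$. There are polynomially many pairs $(Y,z)$ with $z\in\mathcal T(Y)$. Hence, with probability at least $1-Ce^{-c\log^2R}$, the conditions hold for all $Y\in\mathcal Y$ and all $z\in\mathcal T(Y)\cap\mathcal U$. We work on this event.

*Step 2: the test energy.* Let $\psi$ be a solution which does not split, with $\psi(o)\psi(y)\neq0$. Choose $Y\in\mathcal Y$ minimizing
$$\theta=\|\psi\|_{\partial Y}/\|\psi\|_Y$$
among the sets on which $\psi$ is not identically zero. Then $\theta>0$, and
$$\theta\|\psi\|_{Y'}\le\|\psi\|_{\partial Y'}\qquad\text{for all }Y'\in\mathcal Y.\tag{6.1}$$
Lemma 6.1 gives $z\in\mathcal T(Y)\cap\mathcal U$ with $K\sqrt{h(z,\lambda)}\le\varepsilon\theta$. Write $\alpha=\alpha_\psi$. Condition (a), applied to an optimal $D$, gives
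$$\alpha(o,r_j)\le\varepsilon\,\alpha(o,r_{j+1})+2\varepsilon\theta\|\psi\|_{B(o,r_{j+2})} .$$
We have $\|\psi\|_{B(o,r)}\le(1+r)^\beta\|w_o\psi\|$ and $8^\beta\varepsilon\le1/2$. Iteration therefore gives $\alpha(o,r_0)\le C\theta R^\beta\|w_o\psi\|$. By (b),
$$\alpha(x,2^{k_1+1})\le C\theta R^\beta\|w_o\psi\|,\qquad x\in B(x_0,R/5).\tag{6.2}$$

*Step 3: a chain along which $\alpha$ doubles.* Define
$$\ell(x)=\max\Big\{2^{k_0},\ \max_{u\ k\text{-bad}}\Big(3\cdot2^k-\frac{d(x,u)}{17}\Big),\ \frac{d(x_0,x)-R/8}{17}\Big\},$$
where the inner maximum runs over all $k$ and all $k$-bad $u$. Let $r(x)$ be the least power of two which is at least $\ell(x)$.

Suppose that $r=r(x)\le2^{k_1}$. Then $(x,r)$ is good, since otherwise a bad point within distance $r$ would give $\ell(x)\ge2r$. Every $s\in\partial D(x,8r)$ satisfies $d(x,s)\le17r$, and so $r(s)\le2r$. Choose optimal sets $D_s\in\mathcal A(s,r(s))$ and put
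$$\Omega=D(x,8r)\cup\bigcup_sD_s .$$
Then $\Omega\subset B(x,33r)$, $\partial\Omega\subset\bigcup_s\partial D_s$ and $\Omega\in\mathcal Y$. By (5.1) and (6.1),
$$\alpha(x,r(x))\le2\varepsilon\|\psi\|_{\partial\Omega}\le\tfrac12\max_s\alpha(s,r(s)).$$

By (c), $r(x_0)\le2^{k_1}$, and by (6.1), $\alpha(x_0,r(x_0))\ge\theta|\psi(x_0)|>0$. We thus obtain points $x_0,x_1,\dots$ along which $\alpha(x_j,r(x_j))$ at least doubles. They stay in $B(x_0,R/5)$, so we reach a point $x_N$ with $r(x_N)=2^{k_1+1}$. By (c), $d(x_0,x_N)>R/8$. In view of (6.2), the factor $\theta$ cancels and
$$|\psi(x_0)|\le C\,2^{-N}R^\beta\|w_o\psi\|.\tag{6.3}$$

*Step 4: the chain is long.* Consider the steps up to the first exit from $B(x_0,R/8)$. By the definition of $\ell$, both ends of the $j$-th step lie either in $B(x_j,17\cdot2^{k_0})$ or in a ball $B(u,120\cdot2^k)$ with $u$ $k$-bad.

From these balls extract a sequence of distinct ones, consecutive ones intersecting, which joins $x_0$ to the exit point. The walk through their centres has length $n>R/8$, and $n$ is at most twice the sum of their radii. By (d) and the choice of $k_0$,
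$$n\le34\cdot2^{k_0}N+n/2 .$$
Thus $N\ge cR$, and (6.3) gives the result. ∎

Let $P_\lambda$ be the projection onto $\ker(H-\lambda)$, and put
$$Q_I(x,y)=\sum_{\lambda\in I}|\langle\delta_y,P_\lambda\delta_x\rangle|\le1 .$$

**Theorem 6.3.** *Let $X$ be a finitely ramified graph, for example a doubling graph of bounded treewidth. Let $H_0$ be a bounded self-adjoint operator of finite propagation on $\ell^2(X)$, and let $V$ be an i.i.d. potential. Assume (A) or (B).*

*Then $H=H_0+V$ has almost surely pure point spectrum. Moreover, there is a finite non-random set $\mathcal E$, empty in case (A), such that for every compact interval $I\subset\mathbb R\setminus\mathcal E$ there are $C,c,\gamma>0$ with*
$$\mathbb P\big(Q_I(x,y)>Ce^{-\gamma d(x,y)}\big)\le Ce^{-c\log^2(1+d(x,y))},\qquad x,y\in X.\tag{6.4}$$
*In particular, almost surely every eigenspace with $\lambda\in I$ has an orthonormal basis of functions decaying exponentially at rate $\gamma$. Also, for every $p>0$,*
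$$\sup_x\ \mathbb E\ \sup_{t\in\mathbb R}\ \sum_yd(x,y)^p\,\big|\langle\delta_y,e^{-itH}1_I(H)\delta_x\rangle\big|^2<\infty .\tag{6.5}$$

*Proof.* By a covering argument we may take $I$ as in Proposition 6.2. Fix $o$. By the Borel–Cantelli lemma, almost surely the conclusion of that proposition holds for all but finitely many $y$.

Suppose that $\lambda\in I$ is not an eigenvalue and that $\psi$ satisfies (2.1). Then $\psi$ never splits. Since $\psi(o)\ne0$, it decays exponentially, and so it is an eigenfunction, a contradiction. Hence the spectral measure of $\delta_o$ is atomic on $I$. Countably many such intervals cover $\mathbb R\setminus\mathcal E$, and the finite set $\mathcal E$ carries no continuous spectrum. This proves the first assertion.

For (6.4), work on the event of Proposition 6.2 and let $\psi=P_\lambda\delta_o$. If $\psi$ splits along $Y$, then $1_Y\psi\in\operatorname{ran}P_\lambda$, and therefore
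$$0\ne\|1_Y\psi\|^2=\langle1_Y\psi,\delta_o\rangle .$$
Thus $o\in Y$ and $\|1_Y\psi\|^2=\psi(o)=\|\psi\|^2$, which gives $\psi(y)=0$.

Otherwise put $a_\lambda=\|w_oP_\lambda\|_{\mathrm{HS}}$, so that $\|w_o\psi\|\le a_\lambda\|P_\lambda\delta_o\|$. We have $\psi(o)=\|P_\lambda\delta_o\|^2$ and $|\psi(y)|\le\|P_\lambda\delta_o\|\,\|P_\lambda\delta_y\|$. Whichever value attains the minimum in Proposition 6.2, it follows that
$$|\psi(y)|\le Ce^{-\gamma R}a_\lambda\big(\|P_\lambda\delta_o\|+\|P_\lambda\delta_y\|\big).$$
Since $\sum_\lambda a_\lambda^2\le\|w_o\|_{\ell^2}^2$, the Cauchy–Schwarz inequality gives (6.4).

By (6.4) and Borel–Cantelli, all the vectors $P_\lambda\delta_x$ decay at rate $\gamma$, and orthonormalizing them gives the bases. Finally, $Q_I(x,y)$ bounds the matrix element in (6.5), and its expectation decays faster than any power of $d(x,y)$. ∎

**Remark 6.4.** By (6.4), for every Lipschitz function $\phi$ on $X$, the operator $|[\phi,1_I(H)]|^2$ has finite expected trace per unit volume along any exhaustion. This is the localization condition of [2], expressed with a Følner trace of the kind used in [1]. In case (A) it holds in every bounded energy interval.

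**Remark 6.5.** Neither geometric hypothesis can be dropped. Regular trees have treewidth one, and they carry absolutely continuous spectrum at weak disorder [12]. The half-plane lattice is doubling, and it carries Hall Hamiltonians whose absolutely continuous edge spectrum survives weak disorder [3].

**Remark 6.6.** The conclusion of case (A) is false for two-point laws, already on $\mathbb Z$. Let $V=\pm1$ with equal probabilities. Let $A$ exchange the sites $2n$ and $2n+1$. Let $B^{-1}$ act on each pair $\{2n-1,2n\}$ as
$$2^{-1/4}\begin{pmatrix}1&1\\1&i\end{pmatrix}.$$
Then $H_0=BAB^*$ is periodic and has propagation three.

For $\phi=B^*\psi$, the eigenvalue equation becomes the Jacobi equation
$$\big(A+B^{-1}(V-E)(B^{-1})^*\big)\phi=0 .$$
Its transfer matrices across the pairs are i.i.d., continuous in $E$, and have determinant of modulus one. At $E=0$ they are, up to phases, the identity with probability $1/2$, and
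$$\begin{pmatrix}-1&\mp\sqrt2\\ \pm\sqrt2&1\end{pmatrix}$$
with probability $1/4$ each. The last two matrices exchange the lines through $(1,1)$ and $(1,-1)$, multiplying lengths by $(1+\sqrt2)^{\pm1}$. So the logarithm of the length performs a symmetric random walk, and the Lyapunov exponent at $0$ vanishes.

Subexponential solutions then exist, so $0$ is in the spectrum. By the law of large numbers for long blocks and continuity in $E$, for every $\gamma>0$ there is a neighbourhood of $0$ in which, almost surely, no solution decays at rate $\gamma$. Thus Theorem 6.3 cannot hold for this operator with $\mathcal E=\emptyset$.

This example has complex entries. We do not know whether $\mathcal E$ can always be taken empty in case (B), and we claim no decay rate at its points.
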